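# First-passage percolation has no upper critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the passage time $T(0,x)$ of first-passage percolation on $\mathbb Z^d$ has polynomially large fluctuations, in every dimension $d\ge2$ and every direction. It lies in any given unit interval with probability at most $C|x|^{-c/d^2}$, where $c>0$ is an absolute constant. No moment, curvature or wandering assumption is used. In particular, the fluctuation exponent is never zero.

## 1. Introduction

Give the edges of $\mathbb Z^d$ i.i.d. weights $\tau_e$ with law $\nu$ on $[0,\infty)$. Let $T(x,y)$ be the infimum of the total weights of paths from $x$ to $y$. A self-avoiding path attaining the infimum is a *geodesic*. We write $|x|$ for the $\ell^1$ norm.

The fluctuation exponent $\chi$ is defined informally by $\operatorname{Var}T(0,x)\approx|x|^{2\chi}$. It has been an open question whether there is a finite *upper critical dimension*, above which $\chi=0$.

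### Previous results

Alexander [1, Theorem 1.4] considered continuous weights with an exponential moment. He proved that at least one of the following is false:

* **(A)** The limit shape has a direction of curvature, and $\sigma(x)=(\operatorname{Var}T(0,x))^{1/2}$ is comparable to a function of $|x|$ with growth exponent $\chi=0$.
* **(B)** Geodesics in directions of curvature wander by at most order $(|x|\sigma(x))^{1/2}$.
* **(C)** In those directions, $T(0,x)$ falls a fixed multiple of $\sigma(x)$ below its time-constant approximation with probability bounded away from zero.

His theorem does not say which one fails.

For $d\ge3$, the best lower bound on the variance that I know of is Kesten's positive constant [11]. Even non-tightness of the centered passage times appears to have been open. Divergence is known in all dimensions for shape fluctuations [16] and for the non-random fluctuation [12], but those results do not bound the spread of a single passage time.

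More is known for $d=2$.

* Newman and Piza [13] proved $\operatorname{Var}T(0,x)\ge c\log|x|$; see also Pemantle and Peres [14].
* Fluctuations of order at least $\sqrt{\log|x|}$ were established in [7, 8, 5].
* Elboim [9] proved $\sup_a\mathbb P(T(0,x)\in[a,a+1])\le C/\sqrt{\log|x|}$ for absolutely continuous weights.
* Power lower bounds are known in directions where the limit shape is curved, where [13] gives the exponent $1/8$, and for rotationally invariant planar models [4].

The recent results of [2], valid in all dimensions, are upper bounds for rotationally invariant models.

### New results

Let $r$ be the minimum of the support of $\nu$. Following [15], call $\nu$ *useful* if
$$
\nu(\{r\})<p_c(d)\ \text{ when } r=0,\qquad \nu(\{r\})<\vec p_c(d)\ \text{ when } r>0 .
$$
Here $p_c$ and $\vec p_c$ are the thresholds of bond percolation and oriented bond percolation. Every atomless law is useful. Some such condition is necessary, since $T(0,x)$ is tight when $\nu(\{0\})>p_c$. Put
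$$
\kappa_d=2^{-290}(d+1)^{-2}.
$$

**Theorem 1.** *Let $d\ge2$ and let $\nu$ be useful. There is $C=C(d,\nu)$ such that, for every $x\in\mathbb Z^d\setminus\{0\}$,*
$$
\sup_{a\in\mathbb R}\mathbb P\big(a\le T(0,x)\le a+1\big)\le C|x|^{-\kappa_d}.
$$

**Corollary 2.** *Under the same assumptions, for every $0\le\beta<\kappa_d$,*
$$
\sup_a\mathbb P\big(|T(0,x)-a|\le|x|^\beta\big)\longrightarrow0\qquad\text{as }|x|\to\infty .
$$
*Moreover, there is $c>0$ such that $\operatorname{Var}T(0,x)\ge c|x|^{2\kappa_d}$ for all large $|x|$. (The variance may be infinite.)*

Thus **(A) is false in every dimension**, regardless of (B) and (C), and there is no finite upper critical dimension. In the plane, Theorem 1 replaces the logarithmic bounds by a power bound in all directions.

For atomless weights, the only geometric inputs are bounded degree and polynomial growth.

**Theorem 3.** *Let $G$ be a connected graph of bounded degree with a vertex $o$. Suppose that, for some integer $d\ge1$ and all $n\ge1$, the ball of radius $n$ about $o$ has at most $C_0n^d$ vertices. If $\nu$ is atomless, there is $C$ such that, for all $x\ne o$,*
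$$
\sup_a\mathbb P\big(a\le T(o,x)\le a+1\big)\le C\operatorname{dist}(o,x)^{-\kappa_d}.
$$

The proof of Theorem 3 is self-contained, and it covers every model considered in [1]. For laws with atoms, Theorem 1 also uses the existence of geodesics and a theorem of Jacquet, both stated in Section 4. I have not optimized $\kappa_d$, and I do not prove that $\chi$ exists as a limit.

### Idea of the proof

Condition on the geodesic and on all weights except its first $N$. These $N$ weights then follow a product law conditioned on a decreasing event. Reveal them in order, and let $\Phi_u$ be the normalized logarithm of the conditional probability of that event after $u$ steps.

There are only polynomially many concatenations of two geodesics that meet within distance $N$ of the origin. We deduce that the whole process $(\Phi_u)$ stays in a strip of width $O(\log N)$. Such a process has comparable maxima on nearby intervals at most scales.

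Suppose that $T$ has substantial mass in a short interval. Then lowering one weight creates a step in a bounded perturbation of $(\Phi_u)$. Comparing maxima at many scales amplifies this step and reveals information about its location. But lowering a weight at a uniformly random location increases probabilities by at most a bounded factor, so little such information can be available.

Deducing anti-concentration from a hard-to-detect perturbation is a familiar principle; see [7]. Alexander [1] also exploits the many possible locations of a fast segment. The expectation that polynomial growth rules out tree-like behavior was suggested by the cutoff heuristics of Brunet and Derrida [6].

## 2. Anti-concentration on a decreasing event

Fix $t\ge0$ and $\delta>0$ with $q:=\nu([0,t])>0$. Fix a real number $K>0$ and integers $\rho,B\ge1$ and $k\ge0$. Set
$$
m=2^{290}\rho^2,\qquad N=B\,4^{mk}.
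$$
Partition $[N]=\{1,\dots,N\}$ into consecutive intervals of length $B$, called *cells*.

Let $\Omega=[0,\infty)^N$, $\mu=\nu^{\otimes N}$ and $S(\omega)=\sum_i\omega_i$. An index $i$ is *high* in $\omega$ if $\omega_i\ge t+\delta$. We call $\omega'\in\Omega$ a *drop of $\omega$ at $i$* if $i$ is high in $\omega$, $\omega'_i\le t$, and $\omega'_j=\omega_j$ for $j\neq i$.

Let $A\subset\Omega$ be a Borel set with $\mu(A)>0$ that is *decreasing*, meaning closed under lowering coordinates. Put $\pi=\mu(\,\cdot\mid A)$ and $\mathcal F_u=\sigma(\omega_1,\dots,\omega_u)$. In this section $E$ denotes expectation under $\pi$. For bounded Borel $h$ and $u\in[N]$, define
$$
Z_u[h](\omega)=\int (h\mathbf 1_A)(\omega_1,\dots,\omega_u,y)\,\nu^{\otimes(N-u)}(dy),\qquad Z_u=Z_u[1],\qquad h_u=\frac{Z_u[h]}{Z_u},
$$
with $h_u=0$ where $Z_u=0$. Thus $h_u$ is an everywhere-defined version of $E[h\mid\mathcal F_u]$.

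Since $A$ is decreasing, $Z_u$ is largest at the zero vector, and $Z_u(\mathbf 0)\ge\mu(A)>0$. Define
$$
\Phi_u(\omega)=\log\frac{Z_u(\omega)}{Z_u(\mathbf 0)}\in[-\infty,0].
$$
An interval $J$ that is a union of cells is *regular* for $\omega$ if $\Phi_u(\omega)\ge-K$ for all $u\in J$ and every cell of $J$ contains a high index.

**Proposition 4.** *For every $a\in\mathbb R$,*
$$
\pi\big(a<S\le a+\delta,\ [N]\text{ is regular}\big)\le 64^{-k}\,e^{K/(\rho m)}\,(B/q)^{1/4}.
$$

### 2.1 Blocks and tests

For $0\le s\le k$, partition $[N]$ into consecutive intervals of length $B4^{m(k-s)}$, the *blocks of generation $s$*. A block of generation $s<k$ contains $4^m$ blocks of the next generation, its *children*. The blocks of generation $k$ are the cells.

For an interval $I$ and a block $J$, put
$$
M(I)=\max\Big(-K,\ \max_{u\in I}\Phi_u\Big),\qquad w_J=\mathbf 1\{J\text{ regular}\}\,e^{-M(J)/(\rho m)} .
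$$
The weight $w_J$ is $\mathcal F_{\max J}$-measurable, and
$$
\mathbf 1\{J\text{ regular}\}\le w_J\le e^{K/(\rho m)}. \tag{1}
$$
Regularity passes to sub-blocks. So for a child $J'$ of $J$,
$$
w_J\le e^{-(M(J)-M(J'))/(\rho m)}\,w_{J'}\le w_{J'}. \tag{2}
$$

A *test* for $J$ is a quadruple $(f,g,L,\ell)$ of bounded nonnegative Borel functions on $\Omega$, with $f,g\le1$, such that
$$
f(\omega')\ge f(\omega)+g(\omega),\qquad L(\omega')\ge\ell(\omega) \tag{3}
$$
whenever $\omega\in A$ and $\omega'$ is a drop of $\omega$ at an index in $J$. Its *value* is
$$
V=E\big[w_J\,(g_b\,\ell_b)^{1/4}\big],\qquad b=\max J .
$$
Informally, $f$ responds to a drop in $J$, and $L$ is a bet that the drop occurred in $J$.

**Lemma 5 (amplification).** *Let $(f,g,L,\ell)$ be a test of value $V$ for a block $J$ of generation less than $k$. Each child $J'$ of $J$ has a test $(f',g',L',\ell')$, of value $V'$, such that*
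$$
\langle L'\rangle\le L\ \text{ everywhere on }\Omega,\qquad \langle V'\rangle\ge64\,V .
$$
*Here $\langle\cdot\rangle$ is the average over the children of $J$.*

### 2.2 Proof of Lemma 5

**Step 1: a drop creates a step.** Define
$$
\Psi_u=\log\frac{Z_u[1+f]}{Z_u(\mathbf 0)},\qquad \widehat M(I)=\max\Big(-K,\ \max_{u\in I}\Psi_u\Big).
$$
Since $1\le1+f\le2$,
$$
\Phi_u\le\Psi_u\le\Phi_u+\log2,\qquad M(I)\le\widehat M(I)\le M(I)+\log 2. \tag{4}
$$
Let $\omega\in A$, and let $\omega'$ be a drop of $\omega$ at $i\in J$. We claim that
$$
\Psi_u(\omega')=\Psi_u(\omega)\quad(u<i),\qquad \Psi_u(\omega')\ge\Psi_u(\omega)+\tfrac13g_u(\omega)\quad(u\ge i). \tag{5}
$$

The first statement holds because $\Psi_u$ depends only on the first $u$ coordinates. For the second, suppose $(\omega_1,\dots,\omega_u,y)\in A$. Then $(\omega'_1,\dots,\omega'_u,y)$ is a drop of this vector at $i$, and it also lies in $A$. Integrating (3) over such $y$ gives
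$$
Z_u[1+f](\omega')\ge Z_u[1+f](\omega)+Z_u[g](\omega)\ge\big(1+\tfrac12g_u(\omega)\big)Z_u[1+f](\omega).
$$
Since $\log(1+v/2)\ge v/3$ for $v\in[0,1]$, this proves (5).

**Step 2: adding the evidence from $m$ scales.** Write $I^1,I^2,I^3,I^4$ for the quarters of an interval $I$, from left to right. Let $\operatorname{cl}(y)=\max(-1,\min(y,1))$, and set
$$
\psi_I=\operatorname{cl}\left(\frac{\widehat M(I^3)-\widehat M(I^1)}{128\rho}\right).
$$
Call $I$ *balanced* for $\omega$ if $|M(I^3)-M(I^1)|\le126\rho$.

A child $J'$ determines a chain $J=I_0\supset I_1\supset\dots\supset I_m=J'$ in which each interval is a quarter of the previous one. For $0\le j<m$, put
$$
\varepsilon_j=\begin{cases}+1&\text{if } I_{j+1}=I_j^2,\\ -1&\text{if } I_{j+1}=I_j^4,\\ 0&\text{otherwise.}\end{cases}
$$
With $b=\max J$ and $b'=\max J'$, define
$$
Y=\frac1{\sqrt m}\sum_{j=0}^{m-1}\varepsilon_j\psi_{I_j},\qquad Q=\#\{j:\varepsilon_j=1,\ I_j\text{ balanced}\},
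$$
$$
\underline g=\min_{b'\le u\le b}g_u,\qquad z=\mathbf 1\{J\text{ regular}\}\,\frac{Q\,\underline g}{384\rho\sqrt m}.
$$
These are bounded $\mathcal F_b$-measurable functions, depending on $J'$. We claim that if $\omega\in A$ and $\omega'$ is a drop of $\omega$ at $i\in J'$, then
$$
Y(\omega')\ge Y(\omega)+z(\omega). \tag{6}
$$

If $\varepsilon_j=-1$, then $i$ lies to the right of $I_j^3$, so $\psi_{I_j}$ does not change.

If $\varepsilon_j=1$, then $i$ lies between $I_j^1$ and $I_j^3$. By (5), $\widehat M(I_j^1)$ does not change and $\widehat M(I_j^3)$ does not decrease. Hence no term of $Y$ decreases.

Now suppose that $\varepsilon_j=1$, that $J$ is regular for $\omega$, and that $I_j$ is balanced for $\omega$. Regularity and (4) give $\widehat M(I_j^3)=\max_{u\in I_j^3}\Psi_u$ at $\omega$. Since $I_j^3\subset(b',b]$, (5) shows that $\widehat M(I_j^3)$ increases by at least $\underline g(\omega)/3$. By (4) and
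$$
126\rho+\log2+\tfrac13\le128\rho,
$$
an increase of $\underline g(\omega)/3$ is not affected by the truncation $\operatorname{cl}$. So $\psi_{I_j}$ increases by at least $\underline g(\omega)/(384\rho)$. Summing over $j$ proves (6).

**Step 3: the new tests.** Let $\varphi(y)=\frac12(1+\operatorname{cl}(y/3))$. This function is nondecreasing, takes values in $[0,1]$, and has slope $1/6$ on $[-3,3]$. Define
$$
f'=\frac{f+\varphi(Y)}2,\qquad g'=\frac g2+\mathbf 1\{|Y|\le2\}\,\frac{\min(z,1)}{12},
$$
$$
L'=L\,\frac{1+e^{Y}}3,\qquad \ell'=\ell\,\frac{1+e^{Y+z}}3 .
$$
By (3) and (6), this is a test for $J'$.

Since $g'\ge g/2$ and $\ell'\ge\ell/3$, we have
$$
U:=E\big[w_{J'}(g_{b'}\ell_{b'})^{1/4}\big]\le6^{1/4}V'\le2V'. \tag{7}
$$

**Step 4: a random child.** Fix any $\omega\in\Omega$ and choose $J'$ uniformly. The successive choices of quarters are then independent and uniform. The number $\psi_{I_j}(\omega)\in[-1,1]$ is determined before $\varepsilon_j$ is chosen, and $\varepsilon_j$ takes each of the values $\pm1$ with probability $1/4$. Therefore
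$$
\langle Y^2\rangle\le\tfrac12,\qquad \langle e^Y\rangle\le\cosh(m^{-1/2})^m\le e^{1/2}<2 .
$$
The second bound gives $\langle L'\rangle\le L$. The first shows that $|Y|\le2$ for at least $7/8$ of the children.

Mark one quarter of each interval $I$ as follows. If $I$ is balanced, mark $I^2$. Otherwise mark whichever of $I^1,I^3$ has the smaller value of $M$; that value is less than $M(I)-126\rho$.

The number of steps at which the chain enters the marked quarter has law $\operatorname{Bin}(m,1/4)$. By Chebyshev's inequality, it is at least $m/8$ with probability at least $1-12/m\ge7/8$. In that case either $Q\ge m/16$, or $M$ falls by more than $126\rho$ at $m/16$ or more steps. Since $M$ never increases along the chain, the latter implies $M(J)-M(J')\ge7\rho m$.

For each child define the events
$$
\begin{aligned}
D_1&=\{\underline g<2^{-88}g_b\},\\
D_2&=\{M(J)-M(J')\ge7\rho m\},\\
D_3&=\{\underline g\ge2^{-88}g_b,\ |Y|\le2,\ Q\ge m/16\}.
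\end{aligned}
$$
We have shown that every $\omega$ belongs to $D_1\cup D_2\cup D_3$ for at least half of the children. The function $X=w_J(g_b\ell_b)^{1/4}$ does not depend on the child, so
$$
V=E[X]\le2\sum_{p=1}^3\big\langle E[X\mathbf 1_{D_p}]\big\rangle. \tag{8}
$$

**Step 5: the three events.** We show that, for every child,
$$
E[X\mathbf 1_{D_p}]\le2^{-9}V',\qquad p=1,2,3. \tag{9}
$$
Together with (8), this gives $V\le\frac6{512}\langle V'\rangle\le\frac1{64}\langle V'\rangle$ and completes the proof.

For bounded $\alpha,\beta\ge0$, the Cauchy–Schwarz and Jensen inequalities give
$$
E\big[(\alpha\beta)^{1/4}\mid\mathcal F_{b'}\big]\le E[\alpha^{1/2}\mid\mathcal F_{b'}]^{1/2}\,E[\beta\mid\mathcal F_{b'}]^{1/4}\le\big(E[\alpha\mid\mathcal F_{b'}]\,E[\beta\mid\mathcal F_{b'}]\big)^{1/4}. \tag{10}
$$
Recall that $w_{J'}$ is $\mathcal F_{b'}$-measurable, and that $(g_u)$ and $(\ell_u)$ are nonnegative $\pi$-martingales.

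*The event $D_1$.* We first show that
$$
E\big[g_b^{1/2}\mathbf 1_{D_1}\mid\mathcal F_{b'}\big]\le2^{-21}g_{b'}^{1/2}. \tag{11}
$$
Where $g_{b'}=0$, also $g_b=0$ almost surely, so we may assume $g_{b'}>0$. On $D_1$, either $\underline g<2^{-44}g_{b'}$ or $g_b>2^{44}g_{b'}$.

Decompose the first of these events according to the first $u\in[b',b]$ with $g_u<2^{-44}g_{b'}$. At that time,
$$
E[g_b^{1/2}\mid\mathcal F_u]\le g_u^{1/2}\le2^{-22}g_{b'}^{1/2}.
$$
On the second event, $g_b^{1/2}\le2^{-22}g_b/g_{b'}^{1/2}$, and the right side has conditional mean $2^{-22}g_{b'}^{1/2}$. Adding the two contributions gives (11).

Now apply (2), the first inequality of (10) with $\alpha=g_b\mathbf 1_{D_1}$ and $\beta=\ell_b$, then (11) and (7). This yields
$$
E[X\mathbf 1_{D_1}]\le2^{-10}U\le2^{-9}V'.
$$

*The event $D_2$.* Here (2) gives $w_J\le e^{-7}w_{J'}\le2^{-10}w_{J'}$. By (10) and (7),
$$
E[X\mathbf 1_{D_2}]\le2^{-10}U\le2^{-9}V'.
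$$

*The event $D_3$.* We may assume that $J$ is regular, since otherwise $X=0$. As $\sqrt m=2^{145}\rho$, on $D_3$ we have
$$
z\ge\frac{\sqrt m\;2^{-88}g_b}{16\cdot384\rho}=\frac{2^{57}}{6144}\,g_b .
$$
The functions $Y$ and $z$ are $\mathcal F_b$-measurable, and $\min(z,1)e^z\ge z$. Hence, almost surely on this event,
$$
g'_b\,\ell'_b\ge\frac{\min(z,1)}{12}\cdot\frac{e^{z-2}}3\,\ell_b\ge\frac{z\,\ell_b}{36e^2}\ge2^{36}g_b\ell_b ,
$$
where we used $6144\cdot36e^2<2^{21}$. With (2), this gives
$$
X\mathbf 1_{D_3}\le2^{-9}w_{J'}(g'_b\ell'_b)^{1/4}.
$$
By (10), the right side has expectation at most $2^{-9}V'$. This proves (9). ∎

### 2.3 Proof of Proposition 4

A drop lowers $S$ by at least $\delta$. Therefore
$$
f=\mathbf 1\{S\le a\},\qquad g=\mathbf 1\{a<S\le a+\delta\},\qquad L=\ell=1
$$
is a test for $[N]$. Since $g_N=g$ on $A$, (1) shows that its value $V_0$ is at least the probability we want to bound.

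Apply Lemma 5 through all $k$ generations. We obtain a test $(f^J,g^J,L^J,\ell^J)$, of value $V^J$, for each cell $J$. Averaging over cells,
$$
\operatorname{avg}_JL^J\le1\ \text{ on }\Omega,\qquad \operatorname{avg}_JV^J\ge64^kV_0. \tag{12}
$$

Fix $i\in J$, and let $\omega^{i,v}$ be $\omega$ with its $i$th coordinate replaced by $v$. By (3) and because $A$ is decreasing,
$$
(\ell^J\mathbf 1_A)(\omega)\,\mathbf 1\{i\text{ is high in }\omega\}\le\frac1q\int_{[0,t]}(L^J\mathbf 1_A)(\omega^{i,v})\,\nu(dv).
$$
Integrating against the product measure $\mu$ gives
$$
E\big[\ell^J\mathbf 1\{i\text{ high}\}\big]\le q^{-1}E[L^J].
$$

Let $H_J$ be the event that $J$ contains a high index. It is $\mathcal F_{\max J}$-measurable, and $w_J$ vanishes outside it. Use (1), $g^J\le1$ and Jensen's inequality, and then sum the last display over $i\in J$. We get
$$
V^J\le e^{K/(\rho m)}\big(E[\ell^J\mathbf 1_{H_J}]\big)^{1/4}\le e^{K/(\rho m)}\Big(\frac Bq\,E[L^J]\Big)^{1/4}.
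$$
Averaging over cells, Jensen's inequality and (12) give $64^kV_0\le e^{K/(\rho m)}(B/q)^{1/4}$. ∎

## 3. Cutting a geodesic

We keep the parameters of Section 2. Let $G$ be a finite connected graph with i.i.d. edge weights of law $\nu$, and let $T_G$ be its passage time.

To break ties, number the edges $1,2,\dots$ and give edge $j$ the secondary weight $2^j$. Among the self-avoiding paths between two given vertices, the *selected* path is the one that minimizes the pair (total weight, total secondary weight) lexicographically. It is unique, because distinct such paths have distinct edge sets. In every environment, the following hold.

* **(S1)** Every subpath of a selected path is selected. Otherwise, replacing the subpath and erasing loops would give a strictly better path.
* **(S2)** A selected path $\gamma$ remains selected if weights on $\gamma$ are lowered or weights off $\gamma$ are raised. Neither operation decreases the excess weight of any competitor over $\gamma$.

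Let $o,x$ be vertices at graph distance at least $N$, and let $\Gamma$ be the selected path from $o$ to $x$. Index its first $N$ edges by $[N]$. Let $\mathcal H$ be the event that every cell contains the index of an edge of weight at least $t+\delta$. Let $v_N$ be the number of vertices within graph distance $N$ of $o$.

**Proposition 6.** *For every $a\in\mathbb R$,*
$$
\mathbb P\big(a<T_G(o,x)\le a+\delta,\ \mathcal H\big)\le64^{-k}e^{K/(\rho m)}(B/q)^{1/4}+v_Ne^{-K}.
$$

**Proof.** Fix a self-avoiding path $\gamma=(\gamma_0,\gamma_1,\dots)$ from $o$ to $x$. Let $\omega\in\Omega$ be the weights of its first $N$ edges, and let $\xi$ be all the other weights. By (S2), the Borel set
$$
A=A_{\gamma,\xi}=\{\omega:\gamma\text{ is selected in the environment }(\omega,\xi)\}
$$
is decreasing.

Pairs $(\gamma,\xi)$ with $\mu(A)=0$ contribute nothing to any probability, and we discard them. Given $\Gamma=\gamma$ and $\xi$, the vector $\omega$ has law $\mu(\cdot\mid A)$, and $T_G(o,x)$ equals $S(\omega)$ plus a constant. Define $\Phi_u$ using this set $A$. Applying Proposition 4 conditionally gives
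$$
\mathbb P\Big(a<T_G(o,x)\le a+\delta,\ \mathcal H,\ \min_{u\in[N]}\Phi_u\ge-K\Big)\le64^{-k}e^{K/(\rho m)}(B/q)^{1/4}.
$$
It remains to prove that
$$
\mathbb P\Big(\min_{u\in[N]}\Phi_u<-K\Big)\le v_Ne^{-K}. \tag{13}
$$

Fix $\gamma$, $\xi$ and $u$. Put
$$
A^-=\{y\in[0,\infty)^u:(y,\mathbf 0)\in A\},\qquad A^+=\{y\in[0,\infty)^{N-u}:(\mathbf 0,y)\in A\}.
$$
Then $Z_u(\mathbf 0)=\nu^{\otimes(N-u)}(A^+)$. Also $Z_u(\omega)=0$ unless $(\omega_1,\dots,\omega_u)\in A^-$. Therefore
$$
\mu\big(A\cap\{\Phi_u<-K\}\big)=\int Z_u\,\mathbf 1\{Z_u<e^{-K}Z_u(\mathbf 0)\}\,d\nu^{\otimes u}\le e^{-K}\mu(A^-\times A^+). \tag{14}
$$

Suppose $\omega\in A^-\times A^+$. Then $\gamma$ is selected when the weights of its edges $u+1,\dots,N$ are set to zero. By (S1), its initial part from $o$ to $\gamma_u$ is selected in that modified environment. Restoring the weights only raises weights off this initial part. By (S2), the initial part is therefore selected in the actual environment $(\omega,\xi)$.

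The same argument, with edges $1,\dots,u$ set to zero, shows that the part from $\gamma_u$ to $x$ is selected in $(\omega,\xi)$.

Integrate (14) over $\xi$ and sum over $\gamma$ and $u$. The probability in (13) is then at most
$$
e^{-K}\,\mathbb E\,\#\big\{(\gamma,u):u\in[N],\text{ and both parts of }\gamma\text{ cut at }\gamma_u\text{ are selected}\big\}.
$$
In a given environment, such a pair $(\gamma,u)$ is determined by the vertex $\gamma_u$, because selected paths are unique. This vertex lies within distance $N$ of $o$. So there are at most $v_N$ pairs, which proves (13). ∎

## 4. Proofs of the main results

We treat Theorems 1 and 3 together, with $G=\mathbb Z^d$ and $o=0$ in Theorem 1. In both cases, balls of radius $n\ge1$ about $o$ have at most $C_0n^d$ vertices for some $C_0$.

Let $n=\operatorname{dist}(o,x)$, which we may assume is large. Choose
$$
\rho=d+1,\qquad m=2^{290}\rho^2=1/\kappa_d,\qquad K=\rho\log n,\qquad B=\lceil(\log n)^{2d}\rceil .
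$$
Let $k\ge0$ be the largest integer with $N=B4^{mk}\le n$.

For $R\ge n$, let $G_R$ be the subgraph induced by the ball of radius $R$ about $o$. Write $T_R=T_{G_R}(o,x)$, so that $T_R\downarrow T(o,x)$. Let $\mathcal H_R$ be the event $\mathcal H$ for $G_R$.

**Lemma 7.** *In the setting of either theorem, there are $t\ge0$ and $\delta>0$, independent of $x$, such that $\nu([0,t])>0$ and, for all large $n$,*
$$
\limsup_{R\to\infty}\mathbb P(\mathcal H_R^c)\le1/n .
$$

**Proof.** *Atomless weights.* Let $\Delta$ bound the degrees. Choose $t,\delta$ with
$$
0<\nu([0,t])\le\nu([0,t+\delta])\le\frac1{2\Delta}.
$$
If $\mathcal H_R$ fails, some self-avoiding path with $B$ edges, starting within distance $n$ of $o$, has all weights below $t+\delta$. This has probability at most $C_0n^d2^{-B}$, which is at most $1/n$ for large $n$.

*Useful weights on $\mathbb Z^d$.* A useful law is not a point mass. So we can choose $t,\delta$ with $\nu([0,t])>0$ and $\nu([t+\delta,\infty))>0$. We use two known facts about useful laws, neither of which needs a moment assumption.

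First, geodesics exist almost surely [3, Proposition 4.4].

Second, there are $c_1,c_2,c_3>0$ such that, for all $y\in\mathbb Z^d$,
$$
\mathbb P\big(\text{some geodesic from }0\text{ to }y\text{ has fewer than }c_1|y|\text{ edges of weight}\ge t+\delta\big)\le c_2e^{-c_3|y|}. \tag{15}
$$
This is Jacquet's theorem [10, Theorem 1.5], applied to the pattern consisting of a single edge of weight at least $t+\delta$.

The first fact gives $\mathbb P(T_R\ne T(0,x))\to0$ as $R\to\infty$. When $T_R=T(0,x)$, the selected path from $0$ to $x$ in $G_R$ and all its subpaths are geodesics of $\mathbb Z^d$. If $\mathcal H_R$ also fails, there is a geodesic with $B$ edges, all of weight below $t+\delta$, starting at some $v$ with $|v|\le n$.

This geodesic has more than $(\log n)^{2d}$ distinct vertices. So it visits a point $v+y$ with $|y|\ge((\log n)^2-1)/2$. By (15) and translation invariance, the probability that such a geodesic exists is at most
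$$
C_0n^d\sum_{|y|\ge((\log n)^2-1)/2}c_2e^{-c_3|y|},
$$
which is at most $1/n$ for large $n$. ∎

**Proof of Theorems 1 and 3.** Our choices give
$$
64^{-k}\le64(B/n)^{3/m},\qquad e^{K/(\rho m)}=n^{1/m},\qquad v_Ne^{-K}\le C_0/n .
$$
Take $t,\delta$ from Lemma 7. By Fatou's lemma, Proposition 6 and Lemma 7, for every $a$,
$$
\begin{aligned}
\mathbb P\big(a<T(o,x)<a+\delta\big)&\le\liminf_{R\to\infty}\mathbb P(a<T_R<a+\delta)\\
&\le64\,q^{-1/4}B^{1/4+3/m}\,n^{-2/m}+\frac{C_0+1}n .
\end{aligned}
$$
Since $B$ is polylogarithmic in $n$, the right side is at most $Cn^{-1/m}=Cn^{-\kappa_d}$. A closed unit interval is covered by a number of open intervals of length $\delta$ that depends only on $\delta$. Enlarging $C$ to account for this and for small $n$ proves both theorems. ∎

**Proof of Corollary 2.** For $W\ge1$, Theorem 1 gives
$$
\sup_a\mathbb P\big(|T(0,x)-a|\le W\big)\le3CW|x|^{-\kappa_d}.
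$$
Taking $W=|x|^\beta$ proves the first statement.

For large $|x|$, take $W=|x|^{\kappa_d}/(6C)\ge1$. The displayed probability is then at most $1/2$. Hence $\mathbb E(T(0,x)-a)^2\ge W^2/2$ for every $a$, which is the variance bound. ∎
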